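\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\DSF}{\textup{\textsc{Directed-Steiner-Forest}}}
\newcommand{\DES}{\textup{\textsc{$\varphi$-Design}}}
\newcommand{\LC}{\textup{\textsc{Layered-Connection}}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\anc}{\mathrm{anc}}
\newcommand{\reach}[1]{\rightsquigarrow_{#1}}

\title{Approximating Directed Steiner Forest Within a Constant Factor\\
in Graphs of Bounded Treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a constant-factor approximation algorithm for Directed Steiner Forest
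in digraphs of bounded treewidth. The input is a digraph with non-negative edge
costs and a list of $k$ ordered vertex pairs, and the task is to buy a cheapest
set of edges that contains a directed path for every pair. For $n$ vertices and
treewidth $w$, our algorithm is deterministic, runs in time $n^{O(w^2)}$, and
has ratio $O(w^8\log w)$, regardless of $k$ and $n$.

The result extends to every monotone property that is definable in monadic
second-order logic. On graphs of bounded treewidth, a cheapest set that has the
property for each of arbitrarily many given vertex tuples can be approximated
within a constant factor in polynomial time. This includes directed survivable
network design with bounded connectivity requirements.

We also prove that a ratio of $w^{o(1)}$ is impossible for Directed Steiner
Forest unless $\mathrm P=\mathrm{NP}$, and that the standard cut relaxation has
integrality gap $\Omega(\log k/\log\log k)$ on planar acyclic digraphs of
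treewidth at most~$5$.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Problem statement and results}

We study network design with many demands in graphs of bounded treewidth.
If all demands share a root, then dynamic programming finds an optimal network.
Arbitrary demand pairs are harder, because the pairs need not respect the tree
decomposition. Undirected Steiner Forest is already NP-hard for treewidth~$3$,
although it has an approximation scheme for every fixed treewidth~\cite{BHM}.
For the directed problem we know of no earlier guarantee that depends on the
treewidth alone. We obtain such a guarantee, both for directed connectivity and
in a much more general logical setting.

\paragraph{The connectivity setting.}
The \DSF\ problem is the following. The treewidth of a digraph is that of its
underlying undirected graph.

\textbf{Input.} A digraph $G=(V,E)$ with $n$ vertices and rational edge costs
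$c\ge0$, and $k$ ordered pairs $(s,t)$ of distinct vertices, called
\defn{demands}.

\textbf{Output.} A set $F\subseteq E$ of minimum cost that contains a directed
$s$--$t$ path for each demand $(s,t)$.

\begin{theorem}\label{thm:dsf}
On digraphs of treewidth at most $w$, where $w\ge2$, \DSF\ has a deterministic
$O(w^8\log w)$-approximation algorithm with runtime $n^{O(w^2)}$.
\end{theorem}

Here and below, we omit factors that are polynomial in the bit length of the
costs.

\paragraph{The logical setting.}
Fix a formula $\varphi(X,z_1,\dots,z_d)$ of monadic second-order logic (MSO) on
directed or undirected graphs, with quantification over vertices, edges, and
sets of these. The free variable $X$ is a set of vertices and edges, and
$z_1,\dots,z_d$ are vertices, $d\ge1$. We require $\varphi$ to be
\defn{monotone}: enlarging $X$ never turns it from true to false. The \DES\
problem is the following.

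\textbf{Input.} A graph $G=(V,E)$ with rational costs $c\ge0$ on $V\cup E$, and
a list of demands $\bar z\in V^d$.

\textbf{Output.} A set $F\subseteq V\cup E$ of minimum cost such that
$\varphi(F,\bar z)$ holds for each demand $\bar z$.

\begin{theorem}\label{thm:mso}
For every monotone MSO formula $\varphi$ and every $w$, the problem \DES\ has a
deterministic polynomial-time constant-factor approximation algorithm on graphs
of treewidth at most~$w$.
\end{theorem}

For example, $\varphi(X,s,t)$ may say that $X$ contains a fixed number of
edge-disjoint, or internally vertex-disjoint, directed $s$--$t$ paths. The list
of demands does not count towards the treewidth, so Courcelle's theorem does
not solve the problem. Indeed, on an edgeless graph, the formula ``$s\in X$ or
$t\in X$'' expresses the general Vertex Cover problem.

\paragraph{A common framework.}
We derive both theorems from one algorithm, for a problem that we call \LC. In
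this problem, every node of a tree carries a few points, and the purchased
elements open steps from the points of a node to the points of its children.
Demands ask for downward walks.

\paragraph{Lower bounds.}
The ratio in Theorem~\ref{thm:dsf} is best possible up to the value of the
exponent: for some $\delta>0$ and all large $w$, a ratio of $w^\delta$ is
NP-hard to achieve. Moreover, no constant ratio can be certified by the
standard cut relaxation, whose integrality gap is $\Omega(\log k/\log\log k)$
even on planar acyclic digraphs of treewidth at most~$5$. Both results are in
Section~\ref{sec:lower}.

\subsection{Our approach}

We describe the idea for \DSF. Take a rooted tree decomposition of logarithmic
depth. A path for a demand $(s,t)$ must visit one of the $O(w)$ vertices $v$ in
the bag where the branches of $s$ and $t$ meet. Requirements of the form ``$s$
reaches $v$'' and ``$v$ reaches $t$'' run vertically in the tree, and dynamic
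programming handles any number of them exactly. What is hard is to choose $v$
for each demand.

We make this choice with a linear program whose solution is a \emph{random}
subgraph of expected cost at most the optimum. Each demand then has a vertex
$v$ whose two requirements each hold with probability $\Omega(1/w)$. The union
of $O(w\log k)$ samples is likely to meet all these requirements. Our main
technical result, the Rounding Theorem, removes the logarithm. It says that
\emph{all} requirements that hold with probability at least $p$ can be met
simultaneously, at $w^{O(1)}/p$ times the expected cost.

The proof has two parts. First suppose that, near each node of the tree, the
relevant sources lie on a few paths that we have already bought. Then a bounded
number of tests per node certifies that a few samples work at that node. We
discard the parts of the random subgraph that are not needed near failed tests.
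This divides its expected cost by ten and barely changes the probabilities, so
we can iterate. Second, we construct suitable paths in $O(w)$ rounds. Each round
takes away one vertex of every bag that it deals with.

\subsection{Related work}

\paragraph{Directed Steiner Forest.}
In general digraphs there are approximation algorithms with ratios
$O(k^{1/2+\varepsilon})$~\cite{CEGS} and $O(n^{2/3+\varepsilon})$~\cite{BBMRY}.
Dodis and Khanna~\cite{DK} showed that the problem is as hard to approximate as
Label Cover. Our hardness proof is their reduction, routed through a bounded
number of vertices. For fixed $k$ the problem is solvable in polynomial
time~\cite{FR}. For planar digraphs, Friggstad and Mousavi~\cite{FM} obtained
the ratio $O(\log k)$ in the single-source case, and Chekuri and Jain~\cite{CJ}
obtained $O(\log^6k)$ for arbitrary pairs. The latter authors ask for a
polylogarithmic bound on the integrality gap of the cut relaxation in planar
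digraphs. Our example shows that any such bound must be at least nearly
logarithmic.

\paragraph{Linear programs on tree decompositions.}
Remembering all ancestor bags in a decomposition of logarithmic depth is the
device used by Gupta, Talwar, and Witmer~\cite{GTW} for Sparsest Cut.
Chalermsook et al.~\cite{CDLV,CDELV} sample from linear programs derived from
dynamic programs, and obtain polylogarithmic ratios for group connectivity
problems. Our relaxation belongs to this line of work, and we choose the vertex
$v$ by the threshold rule of Hochbaum~\cite{Hoch}.

\paragraph{Avoiding the logarithm.}
For geometric set cover, Varadarajan~\cite{Var} and Chan, Grant, K\"onemann,
and Sharpe~\cite{CGKS} avoid the union bound by sampling in several rounds.
Section~\ref{sec:chains} is in the same spirit, but our requirements need many
edges at once. Reducing the width of a decomposition by removing paths that
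span it is a known idea; see Boja\'nczyk and Pilipczuk~\cite{BP} and Salmasi,
Sidiropoulos, and Sridhar~\cite{SSS}. Our top-down partition into cores is
modelled on the construction of Filtser et al.~\cite{Filtser}, with
probabilities in place of distances.

\paragraph{Meta-theorems.}
A single MSO constraint can be optimized exactly on graphs of bounded
treewidth~\cite{Cour,ALS}. There are approximation meta-theorems for MSO with
weight comparisons~\cite{DGH} and for first-order problems on sparse
graphs~\cite{Dvo}. They do not address an unrestricted list of demands.

\subsection{Overview}

After the preliminaries in Section~\ref{sec:prelim}, we define \LC\ in
Section~\ref{sec:framework} and reduce both settings to it.
Section~\ref{sec:algorithm} contains the algorithm and the statement of the
Rounding Theorem, whose proof takes up Sections~\ref{sec:chains}
and~\ref{sec:correctness}. The lower bounds follow in Section~\ref{sec:lower},
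and Section~\ref{sec:open} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

Graphs have no loops or parallel edges. Trees are rooted and grow downwards,
and every node is its own ancestor. In a tree decomposition $(T,(B_x))$, a
vertex that occurs in two bags occurs in all bags between them. Hence a path of
$G$ that meets two bags meets all bags between them.

A \defn{layout} of $G$ is a tree decomposition with the following properties.
Every inner node has two children, and the bag of the root is empty. Every
vertex and every edge has a leaf of its own, its \defn{cost leaf}, whose bag
contains the vertex or both ends of the edge. Every vertex $v$ has a second
leaf of its own, its \defn{name leaf} $\ell_v$, whose bag contains~$v$.

\begin{proposition}\label{prop:layout}
For a graph with $n$ vertices and treewidth at most $w$, a layout of width
$O(w)$ and depth $O(\log n)$ can be computed in time $n^{O(w)}$.
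\end{proposition}

\begin{proof}
Compute a decomposition of width at most $w$~\cite{ACP}, and turn it into a
binary one of width at most $3w+2$ and depth $O(\log n)$~\cite{Bod}. Assign
each required leaf to a suitable bag, and attach the leaves assigned to a bag
through a balanced binary tree of copies of that bag. Finally add an empty
root, and add dummy leaves where a second child is missing.
\end{proof}

We use Courcelle's theorem in its standard formulation by tree automata.

\begin{proposition}[\cite{Cour,ALS}]\label{prop:automaton}
For each MSO formula $\varphi(X,\bar z)$ and each bound on the width, there is a
finite deterministic bottom-up tree automaton with the following property.
Given a layout of $G$ within this bound, we can label its nodes in polynomial
time so that the following holds for all $X$ and $\bar z$. If we additionally
mark the cost leaves of the members of $X$, and put a mark $i$ on the name leaf
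of each $z_i$, then the automaton accepts exactly if $\varphi(X,\bar z)$ holds
in~$G$.
\end{proposition}

\section{A Common Framework: Layered-Connection}\label{sec:framework}

Let $\Omega$ be a finite ground set, and let $T$ be a tree in which each inner
node has two children. The elements of $\Omega$ sit at distinct leaves of $T$.
We write $\Omega_x$ for the set of elements in the subtree of~$x$.

\begin{definition}\label{def:system}
A \defn{layered system} with parameters $a,q\ge2$ assigns to each node $x$ at
most $a$ \defn{items}, each of them \emph{lower} or \emph{upper}, and a set
$Q_x$ of at most $q$ \defn{points}. The sets $Q_x$ are disjoint, and the root
has no items. A \defn{step} is a pair in $Q_x\times Q_{x'}$, where $x'$ is a
child of $x$. Which items a set $H\subseteq\Omega$ \defn{has}, and which steps
are \defn{open} in $H$, is specified by monotone Boolean functions, as follows.
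\begin{enumerate}
\item[(R1)] A lower item at a leaf $x$ is a function of $H\cap\Omega_x$. A lower
item at an inner node is a function of the lower items at its two children.
\item[(R2)] An upper item at $x$ is a function of the upper items at the parent
of $x$ and the lower items at the sibling of~$x$.
\item[(R3)] A step from $x$ to a child is a function of the upper items at $x$
and the lower items at the two children of~$x$.
\end{enumerate}
A \defn{vertical pair} is a pair $(s,t)\in Q_y\times Q_z$, where $y$ is an
ancestor of $z$. The set $H$ \defn{connects} the pair, written $s\reach{H}t$,
if a walk of zero or more steps that are open in $H$ leads from $s$ to~$t$.
\end{definition}

The \LC\ problem is the following.

\textbf{Input.} A layered system, with its functions given by tables, rational
costs $c\ge0$ on $\Omega$, and a list of demands. A demand consists of at most
$r$ \defn{options}, and an option is a set of vertical pairs.

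\textbf{Output.} A set $F\subseteq\Omega$ of minimum cost that, for each demand,
connects all pairs in at least one of its options.

\medskip
Throughout, we put
\[
\rho(a,q)=(a+q)\,q^4\,(q\log q+\log a).
\]

\begin{theorem}\label{thm:main}
\LC\ has a deterministic approximation algorithm with ratio $O(r\,\rho(a,q))$.
If $T$ has depth $h$, its runtime is $2^{O(a+q^2h)}$ times a polynomial in the
input size.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:dsf}, assuming Theorem~\ref{thm:main}]
Take the layout of Proposition~\ref{prop:layout}, and let $b=O(w)$ bound its bag
sizes. Let $\Omega=E$, with each edge at its cost leaf. For all $u,v\in B_x$,
create the lower item ``$H\cap\Omega_x$ contains a $u$--$v$ path'' and the upper
item ``$H\setminus\Omega_x$ contains a $u$--$v$ path''. The points at $x$ are
$(x,v,+)$ and $(x,v,-)$ for $v\in B_x$. The step from $(x,u,+)$ to $(x',v,+)$ is
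open if $H$ contains a $u$--$v$ path. The step from $(x,u,-)$ to $(x',v,-)$ is
open if $H$ contains a $v$--$u$ path. Steps between different signs are never
open.

To check (R1)--(R3), let $x$ have children $x_1,x_2$. Cut the path in question
into maximal pieces that lie in $\Omega_{x_1}$, in $\Omega_{x_2}$, or outside
$\Omega_x$. The ends of such a piece lie in $B_{x_1}$, in $B_{x_2}$, or in
$B_x$, respectively. So the path exists exactly if the items that the rule may
use, viewed as directed edges, link its two ends. This is a monotone condition.

Let $x$ be a proper ancestor of $z$. Then $H$ connects $(x,u,+)$ to $(z,v,+)$
exactly if $H$ contains a $u$--$v$ path. Indeed, a walk of open steps gives such
a path. Conversely, given the path, we go down from $x$ to $z$. In each bag we
pick a vertex on the part of the path that starts at the previous pick, and in
$B_z$ we pick $v$. The symmetric statement holds for the sign~$-$.

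For a demand $(s,t)$, let $x$ be the lowest common ancestor of $\ell_s$ and
$\ell_t$. Every $s$--$t$ path meets $B_x$. So the demand is expressed by one
option for each $v\in B_x$, consisting of the pairs
\[
\bigl((x,v,-),(\ell_s,s,-)\bigr)\quad\text{and}\quad
\bigl((x,v,+),(\ell_t,t,+)\bigr).
\]
We have $a=2b^2$, $q=2b$, $r=b$, and $h=O(\log n)$. This gives the ratio
$O(w^8\log w)$ and the runtime $n^{O(w^2)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mso}, assuming Theorem~\ref{thm:main}]
Take the same layout, let $\Omega=V\cup E$, and let $\Sigma$ be the state set of
the automaton from Proposition~\ref{prop:automaton}. At each node $x$ other than
the root, create one lower item for each $\sigma\in\Sigma$. It says that some
$X\subseteq H\cap\Omega_x$ makes the automaton reach $\sigma$ at $x$ when no
name leaf is marked. These items obey (R1). There are no upper items.

The points at $x$ are the pairs $(x,\sigma)$ with $\sigma\in\Sigma$. The step
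from $(x,\sigma)$ to $(x',\sigma')$ is open if $H$ has an item $\sigma''$ at the
sibling of $x'$ such that the transition at $x$ produces $\sigma$ from $\sigma'$
at $x'$ and $\sigma''$ at the sibling.

Fix a demand $\bar z$, and let $T'$ be the union of the paths from the root to
the name leaves of $z_1,\dots,z_d$. The \emph{key nodes} are the root, these
leaves, the branching nodes of $T'$, and the children of the branching nodes.
There are at most $4d$ of them. Consider an assignment of states to the key
nodes that is accepting at the root, correct at the marked name leaves, and
consistent with the transition at each branching node. For each such
assignment we create one option. It contains the pair of assigned points for
every two consecutive key nodes of which the upper one is not branching.

The subtrees that hang off $T'$ are disjoint, contain all of $\Omega$, and
contain no marked name leaf. Hence $H$ connects all pairs of some option exactly
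if $\varphi(X,\bar z)$ holds for some $X\subseteq H$. By monotonicity, this is
equivalent to $\varphi(H,\bar z)$. The parameters $a$, $q$, and
$r\le|\Sigma|^{4d}$ are constants, and $h=O(\log n)$.
\end{proof}

\section{The Algorithm}\label{sec:algorithm}

\subsection{Dynamic programming with prizes}

\begin{lemma}\label{lem:dp}
Given rational prizes for some vertical pairs, we can find a set
$H\subseteq\Omega$ that minimizes $c(H)$ minus the total prize of the pairs that
$H$ connects. The runtime is $2^{O(a+q^2h)}$ times a polynomial in the input
size.
\end{lemma}

\begin{proof}
A subproblem $(x,L,U,M)$ consists of a node $x$, sets $L$ and $U$ of lower and
upper items at $x$, and a set $M$ of steps along the path from the root to $x$.
There are at most $2^{a+q^2h}$ subproblems per node.

A set $H\subseteq\Omega_x$ determines all lower items in the subtree of $x$. If
we declare $U$ to be the upper items that hold at $x$, and $M$ to be the open
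steps above $x$, then (R2) and (R3) also determine all upper items and steps
below $x$. Let $D(x,L,U,M)$ be the minimum of $c(H)$ minus the total prize of
the connected pairs that end in the subtree of $x$. The minimum is over all
$H\subseteq\Omega_x$ whose set of lower items at $x$ is exactly $L$, and it is
$\infty$ if there is no such set.

At a leaf there are at most two sets $H$ to try. At an inner node with children
$x_1,x_2$, let $g(x,M)$ be the total prize of the pairs that end at $x$ and are
joined by steps in $M$. Then
\[
D(x,L,U,M)=-g(x,M)+\min_{L_1,L_2}
\bigl(D(x_1,L_1,U_1,M_1)+D(x_2,L_2,U_2,M_2)\bigr).
\]
Here $L_1,L_2$ range over the sets of lower items that produce exactly $L$ by
(R1). The sets $U_i$, and the steps that extend $M$ to $M_i$, are computed from
$U,L_1,L_2$ by (R2) and (R3). The root has a single subproblem, and we recover
an optimal set from it by backtracking.
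\end{proof}

\subsection{The relaxation and the final output}

We may assume that $\Omega$ itself is feasible, since otherwise no set is. Our
linear program has a variable $\mu_H\ge0$ for each $H\subseteq\Omega$, and a
variable $\xi_o\ge0$ for each option $o$ of each demand:
\begin{equation}\label{eq:lp}
\begin{aligned}
\text{minimize}\quad&\textstyle\sum_H\mu_H\,c(H)\\
\text{subject to}\quad&\textstyle\sum_H\mu_H=1,\\
&\textstyle\sum_{o\in\Delta}\xi_o\ge1&&\text{for each demand }\Delta,\\
&\textstyle\sum_{H\text{ connects }f}\mu_H\ge\xi_o
 &&\text{for each option $o$ and each pair }f\in o.
\end{aligned}
\end{equation}
Its value is at most the optimal cost $\OPT$, because $\mu$ may be concentrated
on an optimal solution.

The dual has polynomially many variables, namely $\nu\in\mathbb R$,
$\alpha_\Delta\ge0$, and $\beta_{o,f}\ge0$. It maximizes
$\nu+\sum_\Delta\alpha_\Delta$ subject to
$\alpha_\Delta\le\sum_{f\in o}\beta_{o,f}$ for $o\in\Delta$, and
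\[
\nu\le c(H)-\sum_{(o,f):\,H\text{ connects }f}\beta_{o,f}
\qquad\text{for all }H\subseteq\Omega.
\]
Lemma~\ref{lem:dp} separates these constraints. So the ellipsoid
method~\cite{GLS} finds an optimal solution of~\eqref{eq:lp} with polynomially
many calls to Lemma~\ref{lem:dp}.

\begin{center}
\fbox{\begin{minipage}{0.92\linewidth}
\textbf{Algorithm.}
\begin{enumerate}
\item Solve \eqref{eq:lp}.
\item For each demand, select an option $o$ with $\xi_o\ge1/r$. Let $R$ be the
union of the selected options.
\item Give each pair in $R$ the prize $c(\Omega)+1$, and output the set found by
Lemma~\ref{lem:dp}.
\end{enumerate}
\end{minipage}}
\end{center}

The analysis rests on the following theorem. Only the existence of $F$ matters,
so its proof need not be efficient.

\begin{theorem}[Rounding Theorem]\label{thm:rounding}
In a layered system, let $H$ be a random subset of $\Omega$ with an arbitrary
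distribution, and let $0<p\le1$. There is a set $F\subseteq\Omega$ with
\[
c(F)=O\bigl(\rho(a,q)/p\bigr)\cdot\Ex[c(H)]
\]
that connects every vertical pair $(s,t)$ with $\Pr[s\reach{H}t]\ge p$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming
Theorem~\ref{thm:rounding}]
A set drawn from $\mu$ connects each pair in $R$ with probability at least
$1/r$. So some set of cost $O(r\,\rho(a,q))\cdot\OPT$ connects all of $R$. By
the size of the prizes, Step~3 returns a cheapest set that connects all of $R$.
This set satisfies every demand. The runtime follows from Lemma~\ref{lem:dp}.
\end{proof}

\section{Connecting Pairs that Start on Few Chains}\label{sec:chains}

In this section we prove a special case of the Rounding Theorem. We will need
it for walks that must avoid certain points, where the forbidden points at a
node can be chosen in several ways. Covers provide the notation for this.

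\subsection{Covers and chains}

A \defn{cover} is a rooted forest $\cC$, together with a map $\pi$ from its
nodes to the nodes of $T$ and a set $A_X\subseteq Q_{\pi(X)}$ for each node $X$.
We require that $\pi$ sends every child of $X$ to a child of $\pi(X)$. We say
that $X$ \defn{lies over} $\pi(X)$. The \defn{multiplicity} of the cover is the
largest number of its nodes that lie over one node of~$T$.

The \defn{sites} at $X$ are the pairs $(X,v)$ with $v\in A_X$. A \defn{walk in
the cover} is a sequence of sites, one at each node of a downward path of $\cC$.
It is open in $H$ if the steps between its points are open in $H$. For sites
$s,t$, the notation $s\reach{H}t$ refers to such walks. The \defn{trivial cover}
is $T$ itself with $A_x=Q_x$, and we identify its sites with the points.

Let $F_0\subseteq\Omega$. A \defn{chain} for a node $X$ is a walk in the cover
that is open in $F_0$ and ends at an ancestor of $X$. It may consist of a single
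site. Suppose that each node $X$ comes with a list of chains for $X$. A pair of
sites $(s,t)$ is \defn{tracked} if there is a downward path from the node of $s$
to the node of $t$, and every node on this path lists a chain that
contains~$s$.

\begin{lemma}[Chain Lemma]\label{lem:chain}
Consider a cover of multiplicity at most $\kappa$, with lists of at most
$\lambda$ chains, and put $N=a+\kappa\lambda q$. Let $H\supseteq F_0$ be a random
set, let $Z=\Ex[c(H\setminus F_0)]$, and let $0<p\le1$. There is a set
$F\supseteq F_0$ with
\[
c(F\setminus F_0)=O\bigl((a+q)\,p^{-1}\log N\bigr)\cdot Z
\]
such that $s\reach{F}t$ for every tracked pair with $\Pr[s\reach{H}t]\ge p$.
\end{lemma}

\subsection{One round of sampling and pruning}

\begin{lemma}\label{lem:round}
In the setting of Lemma~\ref{lem:chain}, let $0<\eta\le1$. There are a fixed set
$F_1\supseteq F_0$ and a random set $H'\supseteq F_1$ such that
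\begin{enumerate}
\item[\textup{(a)}] $c(F_1\setminus F_0)=O\bigl((a+q)\,\eta^{-1}\log N\bigr)\cdot Z$;
\item[\textup{(b)}] $\Ex[c(H'\setminus F_1)]\le Z/10$;
\item[\textup{(c)}] $\Pr[s\reach{H'}t]\ge\Pr[s\reach{H}t]-\eta$ for every tracked
pair $(s,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\theta=\eta/(a+q)$. An item is \emph{common} if $H$ has it with probability
at least $\theta$, and \emph{rare} otherwise.

\paragraph{Tests.}
We attach the following tests to a node $x$ of $T$.
\begin{itemize}
\item For each common item at $x$, we test whether a set has this item.
\item Let $X$ lie over $x$, let $C$ be a chain in its list, and let $v$ be a
site at $X$. If some $s\in C$ satisfies $\Pr[s\reach{H}v]\ge\theta$, we take the
lowest such site $s^*$ and test whether a set connects $s^*$ to $v$ in the
cover.
\end{itemize}
There are at most $N$ tests at $x$. Each is monotone, and $H$ passes each with
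probability at least~$\theta$.

Let $F_1$ be the union of $m=\lceil\theta^{-1}\ln(100N)\rceil$ independent
samples of $H$. A node is \emph{good} if $F_1$ passes all its tests, and
\emph{bad} otherwise. A fixed node is bad with probability at most
$N(1-\theta)^m\le1/100$. A node is \emph{flagged} if it is bad or has a bad
child. This has probability at most $3/100$.

\paragraph{Pruning.}
From now on $H$ is independent of the samples. Call a node $x$
\emph{$H$-ordinary} if $H$ has no rare item at $x$. The root is always
$H$-ordinary. Let $\anc_H(x)$ be the lowest $H$-ordinary ancestor of $x$. Define
\[
H'=F_1\cup\{\,e\in H\mid \anc_H(\ell)\text{ is flagged, where $\ell$ is the leaf
of }e\,\}.
\]
The node $\anc_H(\ell)$ does not depend on the samples. So, averaged over the
samples, the quantity $Z'=\Ex_H[c(H'\setminus F_1)]$ is at most $3Z/100$. Also,
$c(F_1\setminus F_0)$ has expectation at most $mZ$. By Markov's inequality, the
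events $Z'>Z/10$ and $c(F_1\setminus F_0)>2mZ$ have probabilities at most $3/10$
and $1/2$. We fix samples for which neither occurs. This gives (a) and~(b).

\paragraph{Items that survive.}
Fix an outcome $H$. Call a node \emph{intact} if $H'$ has every lower item at
this node that $H$ has. We claim:
\begin{equation}\label{eq:intact}
\text{if $\anc_H(x)$ is flagged, then $x$ and its children are intact.}
\end{equation}
We use induction from the leaves. If $x$ is a leaf, then
$H'\supseteq H\cap\Omega_x$, so $x$ is intact. Otherwise, consider a child $x'$
of $x$. There are three cases.
\begin{itemize}
\item If $x'$ is not $H$-ordinary, then $\anc_H(x')=\anc_H(x)$ is flagged, and
induction applies.
\item If $x'$ is $H$-ordinary and bad, then $\anc_H(x')=x'$ is flagged, and
induction applies.
\item If $x'$ is $H$-ordinary and good, then all items that $H$ has at $x'$ are
common, and $F_1$ has them.
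\end{itemize}
So both children are intact. By (R1), so is $x$, which proves~\eqref{eq:intact}.

\paragraph{Walks that survive.}
Let $(s,t)$ be a tracked pair whose nodes lie over $y_0$ and $z$. Let $y$ be the
lowest good ancestor of $z$, or the root if there is none. All nodes after $y$
on the path $P$ from $y$ to $z$ are bad. Note that $y$ does not depend on~$H$.

Suppose that $y$ is $H$-ordinary; this fails with probability at most $a\theta$.
For each node $x\ne z$ of $P$, the node $\anc_H(x)$ then lies on $P$ and has a
bad child, so it is flagged. By~\eqref{eq:intact}, both children of $x$ are
intact. Moreover, $H'$ has all upper items that $H$ has at $y$: either $y$ is the
root and there are none, or $y$ is good and they are common. By (R2), the same
holds at every node of $P$. By (R3), every step along $P$ that is open in $H$ is
open in~$H'$.

If $y$ is an ancestor of $y_0$, this proves (c). Otherwise $y$ is good, and the
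path from $s$ to $t$ in the cover has a node $Y$ over $y$. Call a site $v$ at $Y$
\emph{likely} if $\Pr[s\reach{H}v]\ge\theta$. Since the pair is tracked, $s$ lies
on a chain $C$ in the list of $Y$. For a likely site $v$, the tested site
$s^*\in C$ is at or below $s$. Therefore
\[
s\reach{F_0}s^*\reach{F_1}v .
\]
The probability that $H$ connects $s$ to some site at $Y$ that is not likely is
at most $q\theta$. Outside two events of total probability at most
$(a+q)\theta=\eta$, any $s$--$t$ walk that is open in $H$ thus visits a likely
site $v$ at $Y$, and its part from $v$ to $t$ is open in $H'$. Then
$s\reach{H'}t$, and (c) follows.
\end{proof}

\subsection{Iterating the round}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
If all costs are zero, take $F=\Omega$. Otherwise, let $c_{\min}$ be the least
positive cost. Start with $H_0=H$. For $i=0,1,\dots$, apply
Lemma~\ref{lem:round} to $F_i$ and $H_i$ with $\eta_i=p/2^{i+2}$, and call the
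results $F_{i+1}$ and $H_{i+1}$. The lists stay valid, since a walk that is open
in $F_0$ is open in $F_i$. We have $\Ex[c(H_i\setminus F_i)]\le Z/10^i$. The
total cost of the added elements is therefore at most
\[
\sum_{i\ge0}O\bigl((a+q)\,2^i p^{-1}\log N\bigr)\cdot\frac{Z}{10^i}
=O\bigl((a+q)\,p^{-1}\log N\bigr)\cdot Z .
\]
Stop as soon as $Z/10^i<c_{\min}\,p/2$, and let $F$ consist of $F_i$ and all
elements of cost zero. Then $\Pr[H_i\not\subseteq F]<p/2$. A tracked pair that
$H$ connects with probability at least $p$ is connected by $H_i$ with probability
at least $p-\sum_j\eta_j\ge p/2$. So it is connected by some outcome
$H_i\subseteq F$, and hence by~$F$.
\end{proof}

\section{Proof of the Rounding Theorem}\label{sec:correctness}

Let $H$ and $p$ be as in Theorem~\ref{thm:rounding}, and put
\[
Z=\Ex[c(H)],\qquad \theta_1=\frac{p}{2(q+1)},\qquad
\theta_2=\frac{\theta_1}{4q^2}.
\]
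We first buy a family of walks, called lanes. We then use the lanes as chains in
one last application of Lemma~\ref{lem:chain}.

\subsection{Cores and lanes}

We construct covers $\cC_0,\dots,\cC_q$ such that $\cC_j$ has multiplicity at
most $q^j$ and at most $q-j$ sites per node. The cover $\cC_0$ is the trivial
one.

Suppose that $\cC_j$ is given. A node $X$ is \defn{near} its ancestor $Y$ if,
with probability at least $\theta_1$, some walk in $\cC_j$ from a site at $Y$ to
a site at $X$ is open in $H$. In this case all nodes between $Y$ and $X$ are near
$Y$ as well.

We partition $\cC_j$ into connected parts, called \defn{cores}, from the top
down. Take a highest node $Y$ that is not yet in a core. Form a core from $Y$ and
all its descendants that are near it, and call $Y$ the \defn{top} of this core.
If $Y$ has no site, the core is just $\{Y\}$, and we call it \defn{void}. All
cores of $\cC_q$ are void.

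Now let $j<q$. If $X$ belongs to a non-void core with top $Y$, then $H$ connects
some particular site at $Y$ to some particular site at $X$ with probability at
least $\theta_1/q^2$. Let the list of each node consist of the single sites at
the top of its core, so that all these pairs are tracked. Lemma~\ref{lem:chain},
with $F_0=\emptyset$ and threshold $\theta_1/q^2$, gives a set $F^{(j)}$ that
connects them.

Call a site \emph{usable} if it can be reached from a site at the top of its
core by a walk in $\cC_j$ that is open in $F^{(j)}$. Every node of a non-void
core has a usable site. The nodes of $\cC_{j+1}$ are the usable sites $(X,v)$. If
$X$ is the top of its core, then $(X,v)$ is a root. Otherwise, we choose as its
parent a usable site at the parent of $X$ from which the step to $(X,v)$ is open
in $F^{(j)}$. Finally, we put
\begin{equation}\label{eq:remove}
\pi(X,v)=\pi(X),\qquad A_{(X,v)}=A_X\setminus\{v\}.
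\end{equation}
This cover satisfies the bounds claimed for $\cC_{j+1}$. The \defn{lane} of the
node $(X,v)$ is the sequence of points on the path from its root down to it. It
is a walk in the trivial cover that is open in $F^{(j)}$ and ends at~$v$.

\subsection{Definition of the set $F$}

Let $F_0=F^{(0)}\cup\dots\cup F^{(q-1)}$. In the trivial cover, we give each node
$x$ the following list of chains.
\begin{enumerate}
\item[(L1)] The lanes of all nodes of $\cC_1,\dots,\cC_q$ that lie over~$x$.
\item[(L2)] The single points at $x$. Furthermore, let $X$ be a node of
$\cC_0,\dots,\cC_q$ that lies over $x$, and let $Y$ be the top of the core of $X$
or of the core of the parent of $X$. If $Y$ has a parent $X'$, we include the
single points at $\pi(X')$.
\end{enumerate}
Apply Lemma~\ref{lem:chain} to these lists, the random set $H\cup F_0$, and the
threshold $\theta_2$. Let $F\supseteq F_0$ be the result.

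We have used Lemma~\ref{lem:chain} $q+1$ times. Each time, the threshold was at
least a constant times $p/q^3$, and $\kappa,\lambda\le q^{O(q)}$. Hence
\[
c(F)=(q+1)\cdot O\Bigl(\frac{(a+q)\,q^3}{p}\,(q\log q+\log a)\Bigr)\cdot Z
=O\bigl(\rho(a,q)/p\bigr)\cdot Z .
\]

\subsection{Conclusion of the proof}

The next lemma completes the proof of Theorem~\ref{thm:rounding}, and with it
the proofs of Theorems~\ref{thm:main}, \ref{thm:dsf}, and~\ref{thm:mso}.

\begin{lemma}
If $F$ does not connect a vertical pair $(s,t)$, then $\Pr[s\reach{H}t]<p$.
\end{lemma}

\begin{proof}
Let $s\in Q_y$ and $t\in Q_z$. We may assume $y\ne z$, since otherwise the
probability is zero. Call a point $v$ \emph{reached} if $s\reach{F}v$. So $s$ is
reached and $t$ is not. Call a tracked pair \emph{broken} if its first point is
reached and its second point is not. The set $F$ cannot connect a broken pair.
By the choice of $F$,
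\begin{equation}\label{eq:broken}
\text{$H\cup F_0$ connects a given broken pair with probability less than
$\theta_2$.}
\end{equation}

\paragraph{Choosing lanes.}
We define downward paths $P_j$ in $\cC_j$, where $P_j$ lies over the path from
$y$ to some node $z_j$. Let $z_0=z$, and let $P_0$ be the path from $y$ to $z$.
Given $P_j$, let $K_j$ be the core that contains its first node. Let $X_j$ be
the last node of $P_j$ in $K_j$, and put $z_{j+1}=\pi(X_j)$.

If $K_j$ is void, we stop and put $J=j$; in this case $z_{J+1}=y$. Otherwise, we
choose a node $(X_j,v)$ of $\cC_{j+1}$. Let $P_{j+1}$ be the part of its root
path that lies over the path from $y$ to $z_{j+1}$, and let $\Lambda_{j+1}$ be the
corresponding part of its lane. The process stops with $J\le q$.

The nodes $y=z_{J+1},z_J,\dots,z_0=z$ occur in this order on $P_0$, possibly with
repetitions. For $0\le j\le J$, we call the path from $z_{j+1}$ to $z_j$
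\emph{section~$j$}. The walks $\Lambda_1,\dots,\Lambda_j$ run through all of this
section, and the other walks $\Lambda_i$ end at or above $z_{j+1}$.
By~\eqref{eq:remove},
\begin{equation}\label{eq:allowed}
A_X=Q_{\pi(X)}\setminus(\Lambda_1\cup\dots\cup\Lambda_j)
\qquad\text{for every node $X$ of $P_j$.}
\end{equation}

If $z_{j+1}\ne z_j$, let $Y_j$ be the successor of $X_j$ on $P_j$. It is the top
of a core. Let $Y'_j$ be the first node of $P_j$ after $Y_j$ that is outside
this core, or the last node of $P_j$ if there is no such node. Put
$z'_j=\pi(Y'_j)$. None of these choices depends on the outcome of~$H$.

\paragraph{Classifying the walks.}
Suppose that a walk $W$ from $s$ to $t$ is open in $H$. Call a point of $W$
\emph{pinned} if it lies on one of $\Lambda_1,\dots,\Lambda_J$ or at one of
$z_0,\dots,z_{J+1}$. Both $s$ and $t$ are pinned. So there are two consecutive
pinned points $u,v$ such that $u$ is reached and $v$ is not. They lie in a common
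section $j$ with $z_{j+1}\ne z_j$. The point $u$ is at $z_{j+1}$ or on one of
$\Lambda_1,\dots,\Lambda_j$. The point $v$ is at $z_j$ or on one of
$\Lambda_1,\dots,\Lambda_j$. For fixed $j$, we bound the probabilities of three
cases.

\paragraph{Case 1. $u$ lies on $\Lambda_i$ for some $i\le j$.}
Let $u^*$ be the highest reached point of $\Lambda_i$. If $v$ is at $z_j$, put
$v^*=v$. Otherwise $v$ lies on some $\Lambda_{i'}$, and we let $v^*$ be the lowest
point of $\Lambda_{i'}$ at or above $z_j$ that is not reached. Then
\[
u^*\reach{F_0}u\reach{H}v\reach{F_0}v^* .
\]
The pair $(u^*,v^*)$ is tracked by (L1), using the lanes of the nodes of $P_i$.
So it is broken. Over all outcomes of $H$, there are at most $q$ possibilities
for $u^*$ and at most $2q$ for $v^*$. By~\eqref{eq:broken}, this case has
probability less than $2q^2\theta_2$.

\paragraph{Case 2. $u$ is at $z_{j+1}$, and $v$ is at or above $z'_j$.}
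If $v$ is at $z'_j$, put $v^*=v$. Otherwise $v$ lies on some $\Lambda_{i'}$, and
we let $v^*$ be the lowest point of $\Lambda_{i'}$ at or above $z'_j$ that is not
reached. Then $H\cup F_0$ connects $u$ to $v^*$. Each node of $P_j$ from $Y_j$ to
$Y'_j$ belongs to the core with top $Y_j$, or has its parent in this core. The
parent of $Y_j$ lies over $z_{j+1}$. So $(u,v^*)$ is tracked by (L2), and it is
broken. Again there are at most $2q^2$ possibilities, and the probability is less
than $2q^2\theta_2$.

\paragraph{Case 3. $u$ is at $z_{j+1}$, and $v$ is strictly below $z'_j$.}
Then $Y'_j$ is not the last node of $P_j$. So it is outside the core of $Y_j$,
which means that it is not near $Y_j$. The points of $W$ at the nodes from
$\pi(Y_j)$ to $z'_j$ lie strictly between $u$ and $v$, so they are not pinned.
By~\eqref{eq:allowed}, they form a walk in $\cC_j$ from $Y_j$ to $Y'_j$, and this
walk is open in $H$. Such a walk exists with probability less than~$\theta_1$.

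\medskip
Summing over the at most $q+1$ sections gives
\[
\Pr[s\reach{H}t]<(q+1)(4q^2\theta_2+\theta_1)=p.\qedhere
\]
\end{proof}

\section{Lower Bounds}\label{sec:lower}

We first show that the ratio has to grow polynomially with the treewidth.

\begin{theorem}\label{thm:hard}
There is a constant $\delta>0$ such that, for every sufficiently large fixed
$w$, it is NP-hard to approximate \DSF\ within a factor of $w^\delta$ on acyclic
digraphs of treewidth at most~$w$.
\end{theorem}

\begin{proof}
We use Label Cover in the form given by the PCP theorem and parallel
repetition~\cite{Raz,Feige}. An instance with parameter $m$ is a simple bipartite
graph with sides $U$ and $U'$, where all degrees are $3^m$ in $U$ and $5^m$ in
$U'$. Each edge $uv$ carries a map
$f_{uv}\colon\{1,\dots,7^m\}\to\{1,\dots,2^m\}$. A labeling of the vertices
satisfies $uv$ if $f_{uv}$ maps the label of $u$ to the label of $v$. There is a
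constant $\gamma>0$ such that, for each fixed $m$, it is NP-hard to distinguish
instances where some labeling satisfies all edges from instances where no
labeling satisfies more than a fraction $2^{-\gamma m}$ of them.

Color $U'$ greedily with $15^m$ colors so that vertices with a common neighbor
get different colors, and let $\chi$ be this coloring. Our digraph has the
vertices of $U\cup U'$, a vertex $(u,i)$ or $(v,j)$ for each vertex and each of
its possible labels, and a \emph{hub} $[g,j]$ for each color $g$ and each
$j\le2^m$. Its edges are:
\begin{itemize}
\item $u\to(u,i)$ of cost $1/|U|$, and $(v,j)\to v$ of cost $1/|U'|$;
\item $(u,i)\to[\chi(v),f_{uv}(i)]$ of cost $0$, for each neighbor $v$ of $u$;
\item $[\chi(v),j]\to(v,j)$ of cost $0$.
\end{itemize}
Each edge $uv$ of the instance gives a demand $(u,v)$. Deleting the $30^m$ hubs
leaves a forest, so the treewidth is at most $30^m+1$.

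Since $v$ is the only neighbor of $u$ with color $\chi(v)$, the $u$--$v$ paths
correspond to the label pairs $(i,j)$ with $f_{uv}(i)=j$. A labeling that
satisfies all edges thus gives a solution of cost~$2$.

Conversely, consider a solution of cost $K$. On each side, at most a quarter of
the vertices buy more than $4K$ labels. By regularity, at least half of the
edges have at most $4K$ bought labels at each end. Giving each vertex a random
bought label satisfies an expected fraction of at least $1/(32K^2)$ of the edges.
For instances of the second kind, this forces $K\ge2^{\gamma m/2}/6$. The theorem
follows with $m=\lfloor\log_{30}(w-1)\rfloor$.
\end{proof}

The \defn{cut relaxation} of \DSF\ asks for capacities $x\in[0,1]^E$ of minimum
cost $\sum_e c(e)x_e$ such that each demand, on its own, can route one unit of
flow. It cannot take the place of~\eqref{eq:lp}. The example below is recursive,
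in the style of known lower bounds for network design such as~\cite{CGNS}.

\begin{theorem}\label{thm:gap}
The cut relaxation has integrality gap $\Omega(\log k/\log\log k)$ on planar
acyclic digraphs of treewidth at most~$5$.
\end{theorem}

\begin{proof}
Fix $m\ge2$. We define digraphs $G_0,G_1,\dots$, each with a directed path that
we call its spine. The digraph $G_0$ is a single edge of cost $1$. To obtain
$G_i$, take $m$ copies of $G_{i-1}$ with their demands, and let the spine of the
$j$th copy run from $u_j$ to $v_j$. Join these spines into one by the edges
$v_j\to u_{j+1}$. Add two new vertices $s,t$, the edges $s\to u_j$ and $v_j\to t$
for all $j$, and the demand $(s,t)$. All new edges have cost~$0$.

The digraph is acyclic. For a plane drawing, put the spine on a horizontal line,
the sources above it, and the sinks below it. For a tree decomposition of width
$5$, form a path that alternates between the bags $\{s,t,u_1,v_m,u_j,v_j\}$ and
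$\{s,t,u_1,v_m,v_j,u_{j+1}\}$. Attach the decomposition of each copy at a bag that
contains both ends of its spine.

The digraph $G_m$ has $m^m$ edges of cost $1$ and $k\le m^m$ demands. Each demand
has $m$ edge-disjoint paths. So the capacity $1/m$ on every edge is feasible, at
cost $m^{m-1}$.

An integral solution must contain, for each demand, the whole spine of one of
the $m$ copies directly below it. By induction, it omits at most a fraction
$(1-1/m)^i$ of the unit-cost edges of each copy of $G_i$. In $G_m$ its cost is
therefore at least $(1-1/e)\,m^m$. The gap is at least
$(1-1/e)\,m=\Omega(\log k/\log\log k)$.
\end{proof}

\section{Open Problems}\label{sec:open}

\paragraph{The exponent.}
By Theorems~\ref{thm:dsf} and~\ref{thm:hard}, the best ratio for treewidth $w$ is
$w^{\Theta(1)}$ unless $\mathrm P=\mathrm{NP}$. We have not tried to optimize the
exponent. Is the ratio $O(w)$ achievable?

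\paragraph{The runtime.}
The exponent of $n$ depends on $w$ because Lemma~\ref{lem:dp} remembers the steps
along an entire root path. Is there a constant-factor approximation with runtime
$f(w)\,n^{O(1)}$?

\paragraph{Planar digraphs.}
Our proof needs bags with few vertices, and it says nothing about planar digraphs
of large treewidth. Does the Rounding Theorem have an analogue in which each bag
consists of a few directed paths?

\end{document}
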